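# Unraveling projective and universally Baire sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martin proved Borel determinacy by showing that every Borel set can be unraveled, that is, made clopen by a covering of the game tree. Neeman extended unraveling to $\mathbf\Pi^1_1$ sets using large cardinals. We show that if $\delta$ is a Woodin cardinal, then every $\delta$-universally Baire set can be unraveled. Consequently, for $n\ge1$, all $\mathbf\Pi^1_{n+1}$ sets can be unraveled if there are $n$ Woodin cardinals with a measurable above them. The number of Woodin cardinals is optimal. Given a proper class of Woodin cardinals, unraveling characterizes the universally Baire sets.

## 1. Introduction

We work in ZFC. A *game tree* is a nonempty tree $T$ of finite sequences with no terminal nodes, and $[T]$ is its space of infinite branches. Player I moves at positions of even length and player II at the others. We identify a strategy $\Sigma$ with the tree of positions consistent with it. We write $\Sigma_{\le n}$ for the set of its positions of length at most $n$.

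**Definition** (Martin [10]; see [5, §20.C]). A *covering* of $T$ is a triple $(\tilde T,\pi,\varphi)$ such that:

1. $\tilde T$ is a game tree, and $\pi:\tilde T\to T$ is monotone and preserves length. We also write $\pi$ for the induced map $[\tilde T]\to[T]$.
2. $\varphi$ sends strategies in $\tilde T$ to strategies in $T$ for the same player, and $\varphi(\Sigma)_{\le n}$ depends only on $\Sigma_{\le n}$.
3. For every $x\in[\varphi(\Sigma)]$ there is $y\in[\Sigma]$ with $\pi(y)=x$.

It is a *$k$-covering* if the two trees have the same positions of length at most $k$, and $\pi$ and $\varphi$ are the identity on those levels. It *unravels* $A\subseteq[T]$ if $\pi^{-1}(A)$ is clopen. We call $A$ *unravelable* if for every $k$ some $k$-covering unravels it.

Clopen games are determined, so unravelable sets are determined. Unraveling asks for much more than determinacy, since every strategy in $\tilde T$ must be transferred, whether or not it is winning.

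### Previous results

Martin [9, 10] proved that Borel sets are unravelable. Neeman [15, 16] unraveled $\mathbf\Pi^1_1$ sets from a hypothesis at the level of a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$. He deduced determinacy for the $\sigma$-algebra they generate, from optimal assumptions.

Higher up, determinacy was proved by other methods. Martin and Steel [11] obtained $\mathbf\Pi^1_{n+1}$ determinacy from $n$ Woodin cardinals with a measurable above. Neeman [17, §6] showed that $\delta$-universally Baire sets are determined when $\delta$ is Woodin. These proofs do not produce coverings.

This leaves the problem of whether Martin's method reaches the projective sets. To my knowledge, no large cardinal hypothesis was known to imply that all $\mathbf\Pi^1_2$ sets can be unraveled. The recent paper [8] remarks that little is known about unravelability beyond the Borel sets.

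### New results

Let $T$ be a game tree on a set $X$. Following [3], call $A\subseteq[T]$ *$\delta$-universally Baire* if there are trees $S_0,S_1$ on some $X\times Z$ such that
$$p[S_1]=A,\qquad p[S_0]=[T]\setminus A,\qquad \Vdash_{\mathrm{Col}(\omega,\delta)}[T]\subseteq p[S_0]\cup p[S_1].$$
A set is *universally Baire* if this holds for every infinite cardinal $\delta$. For sets of reals we take $T=\omega^{<\omega}$.

**Theorem A.** *Let $\delta$ be a Woodin cardinal, let $T\in V_\delta$ be a game tree, and let $A_e\subseteq[T]$, for $e<\omega$, be $\delta$-universally Baire. For every $k$ there is a $k$-covering of $T$ that unravels all the $A_e$.*

**Corollary B.**

1. *Let $n\geq1$. If there are $n$ Woodin cardinals with a measurable above them, then every $\mathbf\Pi^1_{n+1}$ set is unravelable. The theory ZFC + "there are $n$ Woodin cardinals", if consistent, does not prove this conclusion.*
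2. *If there are infinitely many Woodin cardinals with a measurable above them, then every set of reals in $L(\mathbb R)$ is unravelable.*

*Both unraveling results also hold for games with moves in $\mathbb R$.*

**Theorem C.** *Assume there is a proper class of Woodin cardinals. The following are equivalent for $A\subseteq\omega^\omega$.*

- (a) *$A$ is universally Baire.*
- (b) *$g^{-1}(A)$ is unravelable for every game tree $T$ and every continuous $g:[T]\to\omega^\omega$.*
- (c) *$\pi^{-1}(A)$ is unravelable for every covering $(T,\pi,\varphi)$ of $\omega^{<\omega}$.*

Conditions (b) and (c) are induction hypotheses used in proofs of Borel determinacy. They correspond to "unravels fully" in [13, §6F] and "universally unravelable" in [8].

We do not improve Neeman's hypothesis for $\mathbf\Pi^1_1$ sets.

### Method and credits

Our method resembles the idea of Aguilera and Müller [1, Lemma 3.3] of analyzing a game on an uncountable set in the extension that collapses that set. There the moves are old, but the runs may be new. We use a collapse twice. In Section 3 we play two games on $V_\delta$ against each other in the collapse of $\delta$. In Section 4 we build the collapse into the covering: the players agree on a *name* for a run of $T$, and then jointly build a filter that interprets it. A single condition can decide whether the named run lies in $A$, and this makes the payoff clopen.

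The auxiliary game and the iteration tree in Section 3 are a variant of Neeman's [17, §6], which builds on Martin and Steel [11]. We give the argument in full because clause 2 in the definition of a covering requires a stronger conclusion, in which dense sets are revealed only during play. A monotone recursion replaces the usual types and local indiscernibles. The first two moves of our covering follow a pattern of offer and choice found in Blass [2] and Martin [10].

## 2. Background on extenders

Throughout Sections 2–4, $\delta$ is a Woodin cardinal.

A *$(\kappa,\eta)$-extender* will mean a short extender $E$ with critical point $\kappa$ and length $\eta$, where $\kappa<\eta<\delta$, the cardinal $\eta$ is inaccessible, and $V_\eta\subseteq\mathrm{Ult}(V,E)$. Its ultrapower map is $j_E$.

For $A\subseteq V_\delta$, call $\kappa<\delta$ *$A$-strong* if for every inaccessible $\eta\in(\kappa,\delta)$ there is a $(\kappa,\eta)$-extender $E$ with
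$$j_E(A\cap V_\kappa)\cap V_\eta=A\cap V_\eta .$$

**Fact 1** ([4, §26]). The cardinal $\delta$ is inaccessible. For every $A\subseteq V_\delta$, the $A$-strong cardinals are unbounded in $\delta$.

**Fact 2** ([17, §1]). Let $M,N$ be inner models of ZFC with the same $V_{\kappa+1}$, and let $E$ be a $(\kappa,\eta)$-extender of $M$. Then $E$ can be applied to $N$. The ultrapower maps of $M$ and $N$ by $E$ agree on their common $V_{\kappa+1}$. Moreover, $\mathrm{Ult}(N,E)$ and $M$ have the same $V_\eta$.

A *nice iteration tree on $V$* is a finite or infinite sequence of models
$$K_0=V,\qquad K_{n+1}=\mathrm{Ult}(K_{n^*},G_n),\qquad n^*\le n,$$
with the following properties. Each $G_n$ is an extender of $K_n$ in the above sense. The lengths of the $G_n$ strictly increase. The critical point $\kappa$ of $G_n$ is below the length of $G_{n^*}$, and $K_{n^*}$ and $K_n$ have the same $V_{\kappa+1}$. Let $h_n:K_{n^*}\to K_{n+1}$ be the ultrapower map.

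**Fact 3** (Martin–Steel [12]; see [17, §2]). Every model obtained in this way is wellfounded. If the tree has length $\omega$, there are no ordinals $\alpha_n$ such that $h_n(\alpha_{n^*})>\alpha_{n+1}$ for all $n$.

The second assertion says that the tree is not *continuously illfounded*. It follows by reflection from the theorem that every nice tree of length $\omega$ on a countable elementary submodel of a sufficiently large $V_\theta$ has a cofinal wellfounded branch.

All these embeddings fix $\delta$, since $\delta$ is inaccessible in $V$ and the extenders lie in $V_\delta$.

## 3. A dichotomy

Let $T\in V_\delta$ be a game tree and let $Q$ be a partial order of any size. A subset of $Q$ is *open* if it is downward closed. Fix open sets $Q_t\subseteq Q$ for $t\in T$, with $Q_\emptyset=Q$.

For $i\in\{\mathrm I,\mathrm{II}\}$ and open $O\subseteq Q$, define a game $H_i(O)$. In round $m$, the player whose turn it is in $T$ plays $x(m)$. Then the opponent of $i$ plays a dense set $D_m\subseteq Q$. Player $i$ wins if there is a sequence $\langle r_m:m<\omega\rangle$ such that, for all $m$,
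$$r_0\in O,\qquad r_m\in Q_{x\restriction m},\qquad r_{m+1}\le r_m,\qquad r_{m+1}\in D_m. \tag{1}$$
Player $i$ does not have to produce this sequence during play.

**Theorem 3.1.** *Suppose that $\mathrm{Col}(\omega,\delta)$ forces:*

> $(\ast)$ *For every $x\in[T]$ there is a $V$-generic filter on $Q$ that meets $Q_{x\restriction m}$ for all $m$.*

*Let $O_{\mathrm I},O_{\mathrm{II}}\subseteq Q$ be open sets with dense union. Then for some $i$, player $i$ has a winning strategy in $H_i(O_i)$.*

The proof occupies the rest of this section.

### 3.1. A recursion

For $q\in Q$, $C\subseteq Q$ and ordinals $\nu$, define subsets of $V_\delta$ by recursion on $\nu$:
$$
\begin{aligned}
U(q,\nu)&=\{(\kappa,\,W(C,\nu')\cap V_\kappa):\ \nu'<\nu,\ C\text{ is dense below }q,\ \kappa\text{ is }W(C,\nu')\text{-strong}\},\\
W(C,\nu)&=\{(t,\lambda,\,U(r,\nu)\cap V_\lambda):\ t\in T,\ r\in C\cap Q_t,\ \lambda\text{ is }U(r,\nu)\text{-strong}\}.
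\end{aligned}
$$
The sets $U(q,\nu)$ increase with $\nu$. Hence there is $\nu^*$ such that $U(q,\nu^*+1)=U(q,\nu^*)$ for all $q\in Q$. Put $U(q)=U(q,\nu^*)$ and $W(C)=W(C,\nu^*)$. Then:
$$\text{if $C$ is dense below $q$ and $\kappa$ is $W(C)$-strong, then }(\kappa,W(C)\cap V_\kappa)\in U(q). \tag{2}$$
When we apply an embedding to $U$ or $W$, we mean these functions of one variable.

### 3.2. An auxiliary game

Given $i$ and $O$, choose a $W(O)$-strong $\kappa_0$ with $T\in V_{\kappa_0}$. Put
$$w_0=W(O)\cap V_{\kappa_0},\qquad \beta_0=\kappa_0+1,\qquad d_0=0.$$
We call $(\kappa_0,w_0,\beta_0)$ *answer $0$*.

The game $\mathcal A_i(O)$ is played between Asker, who takes the role of $i$ in $T$, and Responder, who takes the other role. In round $m$, the appropriate player first plays $x(m)$. Then Asker either passes or makes a query, which Responder must answer at once. Queries and their answers are numbered $1,2,\dots$ in order.

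- **Query $n$** is a tuple $(l,E,\lambda,u)$. Here $l<n$, and $E$ is a $(\kappa_l,\eta)$-extender for some $\eta$. We require
$$\beta_{n-1}<\lambda<\eta\qquad\text{and}\qquad (x\restriction d_l,\lambda,u)\in j_E(w_l).$$
We say that the query is *addressed to $l$*, and we put $d_n=d_l+1$.
- **Answer $n$** is a triple $(\kappa_n,w_n,\beta_n)$ such that $(\kappa_n,w_n)\in u$, $\ w_n\subseteq V_{\kappa_n}$, and $\kappa_n<\beta_n<\delta$.

If query $n$ is made in round $m$, then $d_l\le l\le n-1\le m$. So $x\restriction d_l$ has already been played.

Asker wins if Responder cannot answer some query. Responder wins all infinite runs. The game is open, and therefore determined. So Theorem 3.1 follows from the next two lemmas.

**Lemma 3.2.** *Under the hypotheses of Theorem 3.1, Responder does not have winning strategies in both $\mathcal A_{\mathrm I}(O_{\mathrm I})$ and $\mathcal A_{\mathrm{II}}(O_{\mathrm{II}})$.*

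*Proof.* Suppose that $\tau_{\mathrm I}$ and $\tau_{\mathrm{II}}$ are such strategies. A *joint position* is a pair of positions, one in each game, that are consistent with these strategies, consist of the same number of complete rounds, and have the same moves in $T$.

Every joint position can be extended by a round. In one of the games Responder's strategy supplies the next move in $T$, and Asker copies it into the other game. Asker may then pass or make any legal query in each game, and the strategies supply answers.

Let $\mathbb J$ be the set of joint positions, ordered by extension. Since $|\mathbb J|\le\delta$, the product $\mathbb J\times\mathrm{Col}(\omega,\delta)$ is forcing equivalent to $\mathrm{Col}(\omega,\delta)$. Work in a generic extension by this product. The $\mathbb J$-generic filter gives infinite runs of both games with a common $x\in[T]$.

By $(\ast)$, there is a $V$-generic filter $K$ on $Q$ that meets every $Q_{x\restriction m}$. Fix $i$ with $K\cap O_i\neq\emptyset$, and consider the run of $\mathcal A_i(O_i)$. For $C\in V$, say that $(C,\nu)$ *realizes* answer $l$ if, in $V$, the cardinal $\kappa_l$ is $W(C,\nu)$-strong and $w_l=W(C,\nu)\cap V_{\kappa_l}$.

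**Claim.** Suppose that $(C,\nu)$ realizes answer $l$ and that $r\in C\cap Q_{x\restriction d_l}$. Then the answer to some query addressed to $l$ is realized by a pair $(C',\nu')$ with $\nu'<\nu$ and $C'$ dense below $r$.

To prove the claim, fix a joint position in the generic filter that contains answer $l$ and $x\restriction d_l$. Working in $V$, take any extension of it, and let $n$ be the number of the next query in $\mathcal A_i(O_i)$. Choose a $U(r,\nu)$-strong $\lambda>\beta_{n-1}$, and put $u=U(r,\nu)\cap V_\lambda$. Choose an inaccessible $\eta<\delta$ above $\lambda$, $\kappa_l$ and $\kappa_0$. Since $\kappa_l$ is $W(C,\nu)$-strong, there is a $(\kappa_l,\eta)$-extender $E$ such that
$$(x\restriction d_l,\lambda,u)\in W(C,\nu)\cap V_\eta=j_E(w_l)\cap V_\eta .$$
So $(l,E,\lambda,u)$ is a legal query in the next round.

By density, the generic run contains a query addressed to $l$ whose last coordinate is a subset of $U(r,\nu)$. The first two coordinates of its answer form an element of $U(r,\nu)$. The claim now follows from the definition of $U(r,\nu)$.

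Answer $l_0=0$ is realized by $(C_0,\nu_0)=(O_i,\nu^*)$. Pick $r_0\in K\cap O_i$. Suppose inductively that $d_{l_m}=m$, that $(C_m,\nu_m)$ realizes answer $l_m$, and that $r_m\in K\cap C_m\cap Q_{x\restriction m}$.

The claim gives an answer $l_{m+1}$ with $d_{l_{m+1}}=m+1$. It is realized by some $(C_{m+1},\nu_{m+1})$, where $\nu_{m+1}<\nu_m$ and $C_{m+1}\in V$ is dense below $r_m$. The filter $K$ is $V$-generic and meets the open set $Q_{x\restriction(m+1)}$. So we can pick $r_{m+1}\in K\cap C_{m+1}\cap Q_{x\restriction(m+1)}$.

This produces an infinite descending sequence of ordinals, a contradiction. ∎

**Lemma 3.3.** *If Asker has a winning strategy in $\mathcal A_i(O)$, then player $i$ has a winning strategy in $H_i(O)$.*

*Proof.* Let $\sigma$ be winning for Asker. The tree $\sigma$ has no infinite branch. Let $\rho$ be its rank function.

**The strategy.** While playing $H_i(O)$, player $i$ simulates the auxiliary game and builds a nice iteration tree with models
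$$V=N_0=M_0,\quad N_1,\ M_1,\quad N_2,\ M_2,\ \dots$$
The tree embeddings will be written $j_n:V\to N_n$ and $e_n:V\to M_n$. All critical points will be at least $\kappa_0$, so the embeddings fix $T$ and each of its branches. The maps $e_n$ will also fix answer $0$.

After $n$ queries have been answered, the tree has been built up to $M_n$. The simulated position lies in $M_n$ and is consistent with $e_n(\sigma)$. Its moves in $T$ are those of the actual game, and its answers are $(\kappa_l,w_l,\beta_l)$ for $l\le n$. We maintain the following conditions.

- (i) We have $\beta_0<\dots<\beta_n$. For $l\le n$, the models $N_l$ and $M_n$ have the same $V_{\beta_l}$. For $1\le l\le n$, the extender taken from $N_l$ has length $\beta_l$.
- (ii) For each $l\le n$ we have a sequence $\vec r_l$ of $d_l$ elements of $j_l(Q)$, and a set $C_l\in N_l$, such that $w_l\subseteq j_l(W)(C_l)$. Here $\vec r_0=\emptyset$ and $C_0=O$. For $l\ge1$,
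$$C_l=\{r\in j_l(D_{d_l-1}): r\le\text{the last term of }\vec r_l\}.$$

Player $i$ makes the moves in $T$ that the current image of $\sigma$ dictates, and copies the opponent's moves into the simulation. Passes require no action.

Suppose that in round $m$ the strategy $e_{n-1}(\sigma)$ makes query $n$, namely $(l,E,\lambda,u)$, where $E$ has length $\eta$. Player $i$ waits for $D_m$ and then takes three steps.

*Step 1: interpret the query.* By (i), we can form $N_n=\mathrm{Ult}(N_l,E)$. Let $h:N_l\to N_n$ be the ultrapower map, so that $j_n=h\circ j_l$. By Fact 2, the models $N_n$ and $M_{n-1}$ have the same $V_\eta$. By Fact 2 and (ii),
$$(x\restriction d_l,\lambda,u)\in j_E^{M_{n-1}}(w_l)=h(w_l)\subseteq j_n(W)(h(C_l)).$$
By the definition of $W$, there is
$$r\in h(C_l)\cap j_n(Q_{x\restriction d_l}) \tag{3}$$
such that, in $N_n$, the cardinal $\lambda$ is $j_n(U)(r)$-strong and $u=j_n(U)(r)\cap V_\lambda$.

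Put $\vec r_n=h(\vec r_l)^\frown\langle r\rangle$, and define $C_n$ as in (ii). The required set $D_{d_l}$ has been played, since $d_l\le m$. The set $C_n$ is dense below $r$.

*Step 2: find an answer.* Work in $N_n$. Choose a $j_n(W)(C_n)$-strong $\kappa_n>\eta$, and put $w_n=j_n(W)(C_n)\cap V_{\kappa_n}$. By (2), we have $(\kappa_n,w_n)\in j_n(U)(r)$.

Choose an inaccessible $\beta_n\in(\kappa_n,\delta)$ and a $(\lambda,\beta_n)$-extender $F$ witnessing that $\lambda$ is $j_n(U)(r)$-strong. Then
$$(\kappa_n,w_n)\in j_F^{N_n}(u).$$

*Step 3: make the answer legal.* Since $\lambda<\eta$, we can form $M_n=\mathrm{Ult}(M_{n-1},F)$. Let $h':M_{n-1}\to M_n$ be the ultrapower map, so that $e_n=h'\circ e_{n-1}$.

Apply $h'$ to the simulated position. The result is consistent with $e_n(\sigma)$. The moves in $T$ and all earlier answers are unchanged, because the critical point of $h'$ is $\lambda>\beta_{n-1}$. The last coordinate of the pending query becomes $h'(u)$, which equals $j_F^{N_n}(u)$ by Fact 2. So $(\kappa_n,w_n,\beta_n)$ is a legal answer in $M_n$. Append it, and call the resulting position $P_n$.

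We have
$$\kappa_l<\beta_l\le\beta_{n-1}<\lambda<\eta<\kappa_n<\beta_n,$$
so the iteration tree remains nice. The model $M_n$ has the same $V_{\beta_n}$ as $N_n$, and the same $V_\lambda$ as $M_{n-1}$. Thus (i) persists, and (ii) holds by construction.

All the choices can be made using a fixed wellorder of a sufficiently large set. We have therefore described a strategy for $i$.

**The strategy wins.** Consider a run $x,\langle D_m:m<\omega\rangle$ that follows it. There are infinitely many queries. Otherwise the simulation would continue forever in a single $M_n$, and $e_n(\rho)$ would give an infinite descending sequence of ordinals. So the iteration tree has length $\omega$.

Let $Y$ be the tree of finite sequences that satisfy the conditions in (1) as far as they are defined. Suppose that $i$ loses the run. Then $Y$ is wellfounded; let $\rho'$ be its rank function. By (ii), (3) and induction, $\vec r_n\in j_n(Y)$ for every $n$.

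Assign ordinals to the models of the iteration tree as follows, where $n\ge1$:
$$V\mapsto\max\{\rho(\emptyset),\rho'(\emptyset)\},\qquad N_n\mapsto j_n(\rho')(\vec r_n),\qquad M_n\mapsto e_n(\rho)(P_n).$$
In Step 1, the sequence $\vec r_n$ properly extends $h(\vec r_l)$. In Step 3, the position $P_n$ properly extends $h'(P_{n-1})$, where $P_0=\emptyset$. So every ultrapower map in the tree sends the ordinal assigned to its domain strictly above the ordinal assigned to its target. This contradicts Fact 3. ∎

This completes the proof of Theorem 3.1.

## 4. The covering

We prove a statement stronger than Theorem A.

**Theorem 4.1.** *Let $T\in V_\delta$ be a game tree on $X$. Let $S$ be a tree on $X\times Z$ such that $\mathrm{Col}(\omega,\delta)$ forces $[T]\subseteq p[S]$. For every $k$ there are a $k$-covering $(\tilde T,\pi,\varphi)$ of $T$ and a continuous $f:[\tilde T]\to Z^\omega$ such that*
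$$(\pi(y),f(y))\in[S]\quad\text{for all }y\in[\tilde T].$$

Here $Z$ is discrete. We first treat $k=0$.

### 4.1. Names and offers

Let $\mathbb P=\mathrm{Col}(\omega,\delta)$. Fix a set $\mathcal N$ of $\mathbb P$-names, each forced to be a branch of $T$, such that every name forced to be a branch of $T$ is forced equal to a member of $\mathcal N$. By mixing names, every branch of $T$ in a $\mathbb P$-extension is the value of a member of $\mathcal N$. For each $\dot x\in\mathcal N$, choose a name $\dot z_{\dot x}$ such that
$$\Vdash(\dot x,\dot z_{\dot x})\in[S].$$

Let $Q=\mathcal N\times\mathbb P$, where $(\dot x',p')\le(\dot x,p)$ if and only if $\dot x'=\dot x$ and $p'\le p$. For $t\in T$, let
$$Q_t=\{(\dot x,p):p\Vdash t\subseteq\dot x\}.$$
Call $(\dot x,p)$ *$n$-decisive* if $p$ decides both $\dot x\restriction n$ and $\dot z_{\dot x}\restriction n$. The $n$-decisive conditions form a dense open set.

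For each first move $a$ in $T$, let $T^a$ be the tree of positions compatible with $\langle a\rangle$, and let $Q^a=Q_{\langle a\rangle}$. The set $Q^a$ is nonempty.

The data $T^a$, $Q^a$ and $\langle Q_t\cap Q^a:t\in T^a\rangle$ satisfy $(\ast)$. Indeed, let $G$ be $\mathbb P$-generic and let $x\in[T^a]$ in $V[G]$. Choose $\dot x\in\mathcal N$ with $\dot x^G=x$. Then $(\{\dot x\}\times G)\cap Q^a$ is a $V$-generic filter on $Q^a$, and it meets every $Q_{x\restriction m}$.

Write $H^a_i(O)$ for the games of Section 3 associated with these data. Whenever $i$ has a winning strategy in $H^a_i(O)$, fix one.

An *offer at $a$* is an open set $O\subseteq Q^a$ such that I has a winning strategy in $H^a_{\mathrm I}(O)$. Player $i$ loses every run of $H^a_i(\emptyset)$, so offers are nonempty. For the same reason, Theorem 3.1 applied to the pair $(Q^a,\emptyset)$ shows that $Q^a$ is an offer.

### 4.2. The tree $\tilde T$

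Runs of $\tilde T$ have the form
$$\begin{array}{c|ccccc}\mathrm I&(a,O)&&q_2&&\cdots\\ \hline \mathrm{II}&&q_1&&q_3&\cdots\end{array}$$
The rules are:

- $\langle a\rangle\in T$, and $O$ is an offer at $a$;
- $q_1\in O$ and $q_1\ge q_2\ge q_3\ge\cdots$;
- $q_m$ is $(m+1)$-decisive.

Offers exist and are nonempty and open, so $\tilde T$ is a game tree.

For a position $s$ of length $n\ge2$, let $q(s)=(\dot x,p)$ be its last move. Let $\pi(s)$ be the value of $\dot x\restriction n$ decided by $p$. Put $\pi(\emptyset)=\emptyset$ and $\pi(\langle(a,O)\rangle)=\langle a\rangle$. Then $\pi:\tilde T\to T$ is monotone and preserves length.

All conditions in a run $y$ have the same first coordinate $\dot x$. Let $f(y)$ be the union of the values they decide for the initial segments of $\dot z_{\dot x}$. Then $f$ is continuous, and $(\pi(y),f(y))\in[S]$.

It remains to define $\varphi$ and verify clauses 2 and 3 of the definition of a covering.

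### 4.3. The open set of a strategy

Let $\Sigma$ be a strategy for player $i$ in $\tilde T$. If $i=\mathrm I$, let $(a,O)$ be its first move, and put $O_{\Sigma,a}=O$. If $i=\mathrm{II}$, then for each first move $a$ in $T$ put
$$R_a=\{q:\langle(a,O),q\rangle\in\Sigma\text{ for some offer }O\text{ at }a\},$$
and let $O_{\Sigma,a}$ be the downward closure of $R_a$.

**Lemma 4.2.** *Player $i$ has a winning strategy in $H^a_i(O_{\Sigma,a})$.*

*Proof.* For $i=\mathrm I$, this is the definition of an offer.

For $i=\mathrm{II}$, let $O'$ be the set of conditions in $Q^a$ that are incompatible with every member of $R_a$. Then $O'$ is open, and $O'\cup O_{\Sigma,a}$ is dense in $Q^a$. If $O'$ were an offer, the reply of $\Sigma$ to $(a,O')$ would belong to $O'\cap R_a$, which is empty. So I has no winning strategy in $H^a_{\mathrm I}(O')$. Now apply Theorem 3.1. ∎

### 4.4. The dense sets of a strategy

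Fix $\Sigma$ and $a$ as above, and write $O=O_{\Sigma,a}$. We turn $\Sigma$ into a sequence of dense sets by the usual antichain construction for Banach–Mazur games. Let
$$L=\{3,5,7,\dots\}\ \text{ if }i=\mathrm I,\qquad L=\{4,6,8,\dots\}\ \text{ if }i=\mathrm{II}.$$
In a position whose length is in $L$, the last move was made by $i$.

By recursion on $n\in L$, we define a set of *candidates* of length $n$ and a subset $B_n$ of it.

- For $n=\min L$, the candidates are the positions in $\Sigma$ of length $n$ whose first move has first coordinate $a$.
- For larger $n\in L$, they are the positions in $\Sigma$ of length $n$ that extend a member of $B_{n-2}$.
- $B_n$ is a maximal set of candidates whose last moves are pairwise incompatible. We take the least such set in a wellorder of $\mathcal P(\tilde T)$ fixed independently of $\Sigma$.

The last move of every candidate lies in $O$.

**Lemma 4.3.** *For $n\in L$, the set $O_n=\{q:q\le q(s)\text{ for some }s\in B_n\}$ is dense in $O$.*

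*Proof.* We use induction on $n$. By the maximality of $B_n$, it suffices to show that the last moves of the candidates are dense in $O$. Let $q\in O$.

If $n=3$, let II play a $2$-decisive condition below $q$, and let $\Sigma$ reply.

If $n=4$, choose $\langle(a,O''),q_1\rangle\in\Sigma$ with $q\le q_1$. Let I continue with a $3$-decisive condition below $q$, and let $\Sigma$ reply.

If $n>\min L$, use the induction hypothesis to find $s\in B_{n-2}$ such that $q(s)$ is compatible with $q$. Let the opponent of $i$ continue $s$ with a sufficiently decisive common extension, and let $\Sigma$ reply.

In each case we obtain a candidate whose last move is below $q$. ∎

For $n\in L$, put
$$D_n=O_n\cup\{q\in Q^a:q\text{ has no extension in }O\}.$$
For $n\notin L$, put $D_n=Q^a$. Each $D_n$ is dense in $Q^a$, and it depends only on $a$ and $\Sigma_{\le n}$.

### 4.5. The map $\varphi$

If $i=\mathrm I$, the strategy $\varphi(\Sigma)$ begins with the move $a$ given by $\Sigma$. If $i=\mathrm{II}$, let $a$ be the opponent's first move. In both cases, $\varphi(\Sigma)$ follows the fixed winning strategy for $H^a_i(O_{\Sigma,a})$. It does so against the opponent's actual moves in $T$ and the dense sets $D_0,D_1,\dots$ just defined.

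*Clause 2.* Suppose that $x(m)$ is a move of player $i$. It depends only on $x\restriction m$, on $a$ and $O_{\Sigma,a}$, and on $D_0,\dots,D_{m-1}$. If $i=\mathrm I$, then $a$ and $O_{\Sigma,a}$ are determined by $\Sigma_{\le1}$. If $i=\mathrm{II}$, then $m\geq1$, and $O_{\Sigma,a}$ is determined by $a=x(0)$ and $\Sigma_{\le2}$. In either case $x(m)$ depends only on $x\restriction m$ and $\Sigma_{\le m+1}$, as required.

*Clause 3.* Let $x\in[\varphi(\Sigma)]$ and $a=x(0)$. There is a sequence $\langle r_m:m<\omega\rangle$ satisfying (1) with $O=O_{\Sigma,a}$. For $n\in L$, we have $r_{n+1}\in O\cap D_n=O_n$. Choose $s_n\in B_n$ with $r_{n+1}\le q(s_n)$.

Both $s_n$ and $s_{n+2}\restriction n$ belong to $B_n$, and $r_{n+3}$ lies below both of their last moves. Hence $s_n=s_{n+2}\restriction n$. It follows that
$$y=\bigcup_{n\in L}s_n\in[\Sigma].$$
The condition $r_{n+1}$ belongs to both $Q_{\pi(s_n)}$ and $Q_{x\restriction(n+1)}$. So $\pi(s_n)=x\restriction n$ for all $n\in L$, and $\pi(y)=x$.

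This proves Theorem 4.1 for $k=0$.

### 4.6. Arbitrary $k$

We may assume that $k$ is even. For $s\in T$ of length $k$, let $T/s=\{t:s^\frown t\in T\}$, and let
$$S/s=\{(t,z):|t|=|z|\text{ and }((s^\frown t)\restriction|z|,\,z)\in S\}.$$
In every extension, $(x,z)\in[S/s]$ if and only if $(s^\frown x,z)\in[S]$. So the case $k=0$ applies to $T/s$ and $S/s$. It gives a covering $(\tilde T_s,\pi_s,\varphi_s)$ and a map $f_s$.

Let $\tilde T$ agree with $T$ up to length $k$, and continue above each $s$ as $\tilde T_s$. Put
$$\pi(s^\frown t)=s^\frown\pi_s(t),\qquad f(s^\frown y)=f_s(y).$$
Let $\varphi(\Sigma)$ agree with $\Sigma$ up to length $k$, and follow $\varphi_s(\Sigma/s)$ above each $s\in\Sigma$ of length $k$. All the requirements are inherited from the coverings of the trees $T/s$. ∎

## 5. Proofs of the main results

**Proof of Theorem A.** Let $S^e_0,S^e_1$ witness that $A_e$ is $\delta$-universally Baire. We may assume that these are all trees on $X\times Z$, where $0,1\in Z$. Fix a bijection $\langle\cdot,\cdot\rangle:\omega^2\to\omega$.

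Consider the following condition on a pair $(x,z)$: for every $e$, the value $\varepsilon=z(\langle e,0\rangle)$ is $0$ or $1$, and
$$\big(x,\ m\mapsto z(\langle e,m+1\rangle)\big)\in[S^e_\varepsilon].$$
Let $S$ be the tree of finite pairs that do not yet violate this condition. In $V$ and in all generic extensions, $[S]$ is the set of pairs satisfying it. So $\mathrm{Col}(\omega,\delta)$ forces $[T]\subseteq p[S]$.

Apply Theorem 4.1. For every $e$,
$$\pi^{-1}(A_e)=\{y:f(y)(\langle e,0\rangle)=1\}.$$
This set is clopen because $f$ is continuous. ∎

One cannot replace "countably many sets" by "continuum many sets" in Theorem A. A covering of $\omega^{<\omega}$ that unraveled every singleton would unravel every set of reals, contradicting the existence of an undetermined game.

For a game tree $T$, a continuous $g:[T]\to\omega^\omega$ and $t\in T$, let $g^*(t)$ be the longest sequence of length at most $|t|$ that is an initial segment of $g(x)$ for every branch $x$ through $t$.

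**Lemma 5.1.** *If $A\subseteq\omega^\omega$ is $\delta$-universally Baire and $g:[T]\to\omega^\omega$ is continuous, then $g^{-1}(A)$ is $\delta$-universally Baire.*

*Proof.* For each $n$, the tree $\{t\in T:|g^*(t)|<n\}$ is wellfounded, and it remains so in generic extensions. Hence $x\mapsto\bigcup_m g^*(x\restriction m)$ maps $[T]$ into $\omega^\omega$ in every extension. If $S_0,S_1$ are witnesses for $A$, then the trees
$$\{(t,z):t\in T,\ |z|=|t|,\ (g^*(t),\,z\restriction|g^*(t)|)\in S_\varepsilon\},\qquad\varepsilon=0,1,$$
are witnesses for $g^{-1}(A)$. ∎

**Proof of Corollary B.** We use three standard theorems; see [6, 11, 18, 19].

- (Martin–Steel) If there are $m\geq0$ Woodin cardinals above $\delta$, and a measurable above them and above $\delta$, then every $\mathbf\Pi^1_{m+1}$ set is $\delta^+$-homogeneously Suslin. Hence every $\mathbf\Sigma^1_{m+2}$ set is $\delta^+$-weakly homogeneously Suslin.
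- (Woodin) If $\lambda>\delta$ is a limit of Woodin cardinals with a measurable above it, then every set of reals in $L(\mathbb R)$ is $\delta^+$-weakly homogeneously Suslin.
- (Martin–Solovay [7]) Every $\delta^+$-weakly homogeneously Suslin set is $\delta$-universally Baire.

Let $\delta$ be the least Woodin cardinal, and take $m=n-1$ for part 1. The $\delta$-universally Baire sets are closed under complements. So the sets in question are $\delta$-universally Baire, and Theorem A applies.

For games on $\mathbb R$, use $T=\mathbb R^{<\omega}\in V_\delta$. Apply Lemma 5.1 to the map that codes a sequence of reals by a single real.

For the negative assertion in part 1, suppose that all $\mathbf\Pi^1_{n+1}$ sets are unravelable. Then they are determined. By [14], $\mathbf\Pi^1_{n+1}$ determinacy implies that $M_n^\sharp$ exists, and hence that ZFC with $n$ Woodin cardinals is consistent. The assertion follows from Gödel's second incompleteness theorem. ∎

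**Proof of Theorem C.** For (a)⇒(b), choose a Woodin cardinal $\delta$ with $T\in V_\delta$, and apply Lemma 5.1 and Theorem A. The implication (b)⇒(c) is immediate.

We prove (c)⇒(a) in ZFC. By Feng, Magidor and Woodin [3], $A$ is universally Baire if and only if $g^{-1}(A)$ has the Baire property for every infinite cardinal $\lambda$ and every continuous $g:\lambda^\omega\to\omega^\omega$. Fix such $\lambda$ and $g$.

Define a game tree $T$ as follows. Player I begins with a pair $(a,\varepsilon)\in\omega\times2$. Player II then has up to two options.

- II may play a natural number. All later moves are then natural numbers.
- If $\varepsilon=1$, II may instead play $s_1\in\lambda^{<\omega}$ such that $|g^*(s_1)|\ge2$ and $g^*(s_1)(0)=a$. The players then continue with $s_1\subsetneq s_2\subsetneq\cdots$, subject to $|g^*(s_n)|\ge n+1$.

Under the first option, $\pi$ forgets $\varepsilon$. Under the second, $\pi$ sends the position ending in $s_n$ to $g^*(s_n)\restriction(n+1)$.

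Either player can prevent the second option from being used. Let $\varphi(\Sigma)$ follow $\Sigma$ against an opponent who does so. Then $(T,\pi,\varphi)$ is a covering of $\omega^{<\omega}$.

By (c), some $2$-covering $(T',\pi',\varphi')$ of $T$ unravels $\pi^{-1}(A)$. It follows that the game with payoff $\pi^{-1}(A)$ is determined from each position $p\in T$ of length $2$. To see this, take a winning strategy in the clopen game above $p$ in $T'$, and extend it to a strategy $\Sigma$ containing $p$. Then $p\in\varphi'(\Sigma)$, and every run of $\varphi'(\Sigma)$ through $p$ lifts to a run of $\Sigma$ through $p$.

Now let $s\in\lambda^{<\omega}$ satisfy $|g^*(s)|\ge2$, and put $p=\langle(g^*(s)(0),1),s\rangle$. The game above $p$ is the Banach–Mazur game for $g^{-1}(A)$ in the basic open set given by $s$. Its moves are restricted to dense open sets of finite sequences, which does not affect who has a winning strategy. By the Banach–Mazur theorem [5, §8.H], the set $g^{-1}(A)$ is either meager in this basic open set or comeager in a smaller one.

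Such $s$ are dense in $\lambda^{<\omega}$. So there is a family of disjoint basic open sets, with dense union, in each of which $g^{-1}(A)$ is meager or comeager. Therefore $g^{-1}(A)$ has the Baire property. ∎
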